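# Bourgain–Brezis inequalities on Riemannian manifolds and uniform spectral gaps for the Hodge Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chanillo, Van Schaftingen and Yung asked on which geometries the Bourgain–Brezis inequality holds globally. We prove that it holds on every complete manifold with nonnegative Ricci curvature and Euclidean volume growth. On orientable Ahlfors regular manifolds, with no curvature assumption, its local form in all degrees is equivalent to a homological condition on balls. In contrast, it fails on a Cartan–Hadamard manifold of bounded curvature in each dimension $n\ge3$. The method also proves two conjectures on the first positive eigenvalue of the Hodge Laplacian, one due to Honda and Mondino and one due to Lott.

## 1. Introduction

Bourgain and Brezis [BB] proved that on $\mathbb R^n$, for smooth compactly supported vector fields $\phi$,
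$$\Big|\int\langle f,\phi\rangle\Big|\le C\|f\|_{L^1}\|\nabla\phi\|_{L^n}\qquad\text{whenever }\operatorname{div}f=0. \tag{BB}$$
Van Schaftingen [VS] gave a direct proof, Lanzani and Stein [LS] treated forms, and Hernandez and Spector [HS] obtained the optimal Lorentz refinement.

Chanillo, Van Schaftingen and Yung [CVY] proposed to determine the geometric structures on which (BB) holds globally. They proved it on symmetric spaces of noncompact type. Baldi, Franchi and Pansu [BFP] constructed local $L^1$ homotopies under bounded geometry. Goodman, Hernández and Spector [GHS] proved the Lorentz estimates on closed manifolds, with constants depending on the manifold. These results use a transitive group or control of the metric in charts. We assume neither.

### Results

Throughout, $M$ is a complete connected Riemannian $n$-manifold without boundary, $n\ge2$. Homology has real coefficients. A *$k$-cycle* is a $k$-current $T$ of finite mass $\mathbf M(T)$ with $\partial T=0$, and $|T|$ denotes its mass measure. A divergence-free $L^1$ vector field is a $1$-cycle.

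For $A\ge1$ and $0<R\le\infty$, consider the following conditions, required for all $x\in M$ and $0<r<R$.

- **(V)** $A^{-1}r^n\le\operatorname{vol}B(x,r)\le Ar^n$.
- **(Ric)** $\operatorname{Ric}\ge-(n-1)R^{-2}$.
- **(Top)** $M$ is orientable, and $H_j(B(x,r))\to H_j(B(x,Ar))$ is zero for all $j\ge1$.

**Theorem 1.** *Assume (V). Assume also either (Ric) and $k=1$, or (Top) and $1\le k\le n-1$. Then for every $k$-cycle $T$ and every smooth compactly supported $k$-form $\phi$,*
$$|T(\phi)|\le C(n,A)\,\mathbf M(T)\big(\|d\phi\|_{L^n}+R^{-1}\|\phi\|_{L^n}\big).$$
*If $n\ge3$, then $\|d\phi\|_{L^n}$ can be replaced by the weak norm $\|d\phi\|_{L^{n,\infty}}$.*

By volume comparison, this gives (BB) on the following classes.

1. Manifolds with $\operatorname{Ric}\ge0$ and Euclidean volume growth. Here $R=\infty$, so only $d\phi$ appears on the right.
2. Cartan–Hadamard manifolds with Euclidean volume growth. Again $R=\infty$, and all degrees are covered.
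3. Manifolds with Ricci curvature bounded below, $\inf_x\operatorname{vol}B(x,1)>0$, and positive bottom of the spectrum. Indeed, the spectral inequality applied to $|\phi|^{n/2}$ gives $\|\phi\|_{L^n}\le C\|\nabla\phi\|_{L^n}$. This class contains the spaces of [CVY].

In item 1, neither the volume assumption nor the restriction on the degree can be dropped. On $\mathbb R^{n-1}\times S^1$, and on the Ricci-flat Eguchi–Hanson space, there is a parallel form $\omega$ with a nonzero period, of degree $1$ and $2$ respectively. In both cases logarithmic cutoffs $\chi$ make $\|\nabla(\chi\omega)\|_{L^n}$ arbitrarily small.

**Theorem 2.** *Assume (V) with $R=\infty$.*

*(a) Under the hypotheses of Theorem 1, there is $C=C(n,A)$ such that*
$$|T(\phi)|\le C\,\mathbf M(T)\,\|d\phi\|_{L^n(B(x,Cr))} \tag{1}$$
*for all $k$-cycles $T$ compactly supported in $B(x,r)$ and all smooth $k$-forms $\phi$ on $B(x,Cr)$. Moreover, every smooth exact $(k+1)$-form $\omega\in L^n(M)$ has a weak primitive bounded by $C\|\omega\|_{L^n}$.*

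*(b) If $M$ is orientable, then (1) holds with some $C$ for all $1\le k\le n-1$ if and only if (Top) holds with some $A$.*

This is a counterpart for forms of Semmes' Poincaré inequality for functions on Ahlfors regular, linearly locally contractible manifolds [Se, BMW].

In view of [CVY], one might expect (BB) on every Cartan–Hadamard manifold. In dimension two it follows from the isoperimetric inequality. In higher dimensions, a logarithmic excess of volume can already destroy it.

**Theorem 3.** *For each $n\ge3$ there is a complete metric on $\mathbb R^n$ with $-C\le\sec\le0$ and $\operatorname{vol}B(0,r)\le Cr^n(\log r)^{3/2}$ for $r\ge2$, on which (BB) fails for smooth compactly supported $f$ and $\phi$.*

Finally, let $\lambda_j^{(p)}$ be the $j$-th positive eigenvalue of the Hodge Laplacian on $p$-forms.

**Theorem 4.** *Let $M$ be closed, with $\operatorname{diam}M\le d_0$ and $\operatorname{vol}M\ge v_0>0$. Then*
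$$\lambda_j^{(p)}\ge c(n,d_0,v_0)\,j^{2/n}>0\qquad(j\ge1)$$
*in each of the following cases:*

*(a) $\operatorname{Ric}\ge-(n-1)$, and either $p=1$ or $n\le4$;*

*(b) $\sec\ge-1$, and $p$ is arbitrary.*

For $j=p=1$, part (a) is the conjecture of Honda and Mondino [HM], who proved it for $n\le4$ under a two-sided Ricci bound. For $j=1$, part (b) was conjectured by Lott [L1]. The order $j^{2/n}$ matches his upper bound [L2]. Lower bounds were also known under two-sided sectional curvature bounds [CoC], and under lower bounds on both the Ricci curvature and the injectivity radius [BMT].

### Method

We construct, at every scale, simplices that are spread out into currents with $L^2$ densities of Euclidean size. Sections 2 and 3 derive Theorems 1, 2 and 4 from their existence. The surgery used there follows an idea of Gromov [G] and Wenger [W]; a related surgery on curves appears in [HS].

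Section 4 constructs the simplices under (Top), by a quantitative Poincaré duality in the spirit of [Se]. Section 5 constructs them under (Ric), by proving a local Poincaré inequality for $1$-forms. Section 6 proves Theorem 3.

## 2. Diffuse simplices

Sections 2–5 assume (V). Constants depend only on $n$ and $A$ unless stated otherwise. A radius is *small* if it is at most $cR$, where the constant $c>0$ is decreased finitely many times. *Dyadic* means an integer power of $2$.

### Two elementary principles

There are only finitely many integer matrices of bounded size with bounded entries. This gives the first principle.

**(F)** For such a matrix $L$, every $y\in\operatorname{im}L$ has a preimage of norm at most $C|y|$. Every $x$ lies within $C|Lx|$ of $\ker L$. The kernel has a basis of integer vectors of norm at most $C$.

The second principle is the method of acyclic models. Let $\mathcal C_m(r)$ be the real vector space whose basis consists of the tuples $\sigma=(x_0,\dots,x_m)$ in $M$ of diameter at most $r$. It carries the usual boundary operator. Put $x*\sigma=(x,x_0,\dots,x_m)$. Then $z=\partial(x*z)+x*\partial z$ in positive degree. In degree zero, "cycle" will mean "of total weight zero", and the identity holds for cycles.

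Consider a chain map $F$ from $\mathcal C(r)$, or from a subcomplex spanned by tuples, to tuples, singular chains or currents. Call it *local* if $F\sigma$ is supported within distance $Cr$ of $\sigma$, and vertices are sent to $0$-chains of total weight $1$. Local maps, and homotopies $F'-F=\partial H+H\partial$ between them, are built by induction on the degree:
$$F\sigma=\text{a filling of }F\partial\sigma,\qquad H\sigma=\text{a filling of }F'\sigma-F\sigma-H\partial\sigma. \tag{2}$$
The chains to be filled are cycles. Suppose that in the target, cycles of degree at most $k$ in a small ball can be filled in a concentric ball of comparable radius. Then (2) defines $F$ through degree $k+1$ and $H$ through degree $k$, with $H\sigma$ supported within $Cr$ of $\sigma$. Bounds on fillings give bounds on $F$ and $H$. When the target consists of tuples, we fill by cones.

### From currents to chains

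For small dyadic $r$, fix a maximal $r$-separated set $X_r$. Fix a smooth partition of unity $(\psi_y)_{y\in X_r}$ with $\operatorname{supp}\psi_y\subset B(y,2r)$ and $|d\psi_y|\le C/r$. For a compactly supported $m$-current $U$ of finite mass, set
$$c_rU=\sum U(\psi_{y_0}\,d\psi_{y_1}\wedge\dots\wedge d\psi_{y_m})\,(y_0,\dots,y_m)\in\mathcal C_m(4r).$$
Apply the same formula to $[0,1]\times U$, using the partition of unity formed by $(1-t)\psi_y$, $y\in X_r$, and $t\psi_y$, $y\in X_{2r}$. This defines $h_rU\in\mathcal C_{m+1}(8r)$.

Call $U$ *normal* if $\partial U$ also has finite mass. Since $\sum\psi_y=1$ and $\sum d\psi_y=0$, on normal currents we have
$$\partial c_r=c_r\partial,\qquad c_{2r}-c_r=\partial h_r+h_r\partial. \tag{3}$$
In both $c_rU$ and $h_rU$, the coefficient of a tuple beginning with $y_0$ is at most $Cr^{-m}|U|(B(y_0,4r))$ in absolute value. For $h_r$ this holds because one differential is used in the $t$ direction. By (V), boundedly many tuples occur for each $y_0$.

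**Definition.** $M$ has *diffuse simplices of order $k$* if, for each small dyadic $r$, there are a local chain map $D_r$ on $\mathcal C_m(8r)$, $m\le k+1$, and a linear map $E_r$ on $\mathcal C_m(8r)$, $m\le k$, with the following properties. The currents $D_r\sigma$ and $E_r\sigma$ have $L^2$ densities supported within $Cr$ of $\sigma$, and
$$D_{2r}-D_r=\partial E_r+E_r\partial,\qquad \|D_r\sigma\|_2\le Cr^{m-n/2},\qquad\|E_r\sigma\|_2\le Cr^{m+1-n/2}.$$

**Proposition 5.** *$M$ has diffuse simplices of order $n-1$ under (Top), and of order $1$ under (Ric).*

This is proved in Sections 4 and 5. Until then, assume that $M$ has diffuse simplices of order $k$.

### A homotopy formula

Put
$$P_r=D_rc_r,\qquad G_r=E_rc_{2r}+D_rh_r,\qquad \mathcal A_r\omega(x)=r^{-n/2}\|\omega\|_{L^2(B(x,Cr))},$$
with $C$ large. By (V), $\mathcal A_r$ is uniformly bounded on $L^p$ for $2\le p\le\infty$. The coefficient bounds give, in dimensions $m\le k$,
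$$|P_rU(\phi)|\le C\int\mathcal A_r\phi\,d|U|,\qquad |G_rU(\omega)|\le Cr\int\mathcal A_r\omega\,d|U|. \tag{4}$$
In particular, the sum $S_rU=-\sum_{s<r}G_sU$ over dyadic $s$ converges in mass.

**Lemma 6.** *For compactly supported normal currents $U$ of dimension $m\le k$,*
$$U=P_rU+\partial S_rU+S_r\partial U. \tag{5}$$

*Proof.* By (3), $P_{2r}-P_r=\partial G_r+G_r\partial$. So it suffices to show that $P_rU(\phi)\to U(\phi)$ as $r\to0$ for each test form $\phi$. Embed $M$ properly in some $\mathbb R^N$ and extend $\phi$. In this proof, constants may depend on $U$, $\phi$ and the embedding.

Let $L\sigma$ be the affine simplex with vertices $\sigma$. Both $L\sigma$ and $D_r\sigma$ have mass $O(r^{\dim\sigma})$. Using straight cones in (2), we get $D_r-L=\partial H+H\partial$ with $\mathbf M(H\sigma)=O(r^{\dim\sigma+1})$. Hence
$$(P_rU-Lc_rU)(\phi)=Hc_rU(d\phi)+Hc_r\partial U(\phi)=O(r).$$
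For $x\in\operatorname{supp}\psi_{y_0}$,
$$L\sigma(\phi)=\tfrac1{m!}\phi_x(y_1-y_0,\dots,y_m-y_0)+O(r^{m+1}).$$
Let $F_r=\sum_y\psi_y\,y:M\to\mathbb R^N$. Since $dF_r=\sum_y(y-y_0)\,d\psi_y$, summation gives $Lc_rU(\phi)=U(F_r^*\phi)+O(r)$. Near $\operatorname{supp}U$ we have $|dF_r|=O(1)$ and $|F_r-\mathrm{id}|=O(r)$. The straight-line homotopy therefore gives $U(F_r^*\phi)=U(\phi)+O(r)$. ∎

For currents supported in $B(x,r)$, define the *cone operator*
$$KU=D_r(x*c_rU)+S_rU.$$
By (5), normal currents of dimension $1\le m\le k$ satisfy
$$U=\partial KU+K\partial U. \tag{6}$$
By (4) and the bound on $D_r$, in dimensions $0\le m\le k$,
$$|KU(\omega)|\le C\sum_{s\le r}s\int\mathcal A_s\omega\,d|U|,\qquad \mathbf M(KU)\le Cr\,\mathbf M(U). \tag{7}$$

## 3. Proofs of Theorems 1, 2 and 4

### Proof of Theorem 1

Write $\|\omega\|$ for the $L^n$ norm if $n=2$ and for the $L^{n,\infty}$ norm if $n\ge3$.

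*Step 1: one scale.* Let $\nu$ be a measure with $\nu(M)\le\mathfrak m$ and $\nu(B(y,s))\le\theta\mathfrak m$ for all $y$. We claim that
$$s\int\mathcal A_s\omega\,d\nu\le C\theta^{1/(2n)}\,\mathfrak m\,\|\omega\|. \tag{8}$$
For $y\in X_s$, put $a_y=s\sup_{B(y,s)}\mathcal A_s\omega$. Hölder's inequality and bounded overlap give $\|a\|_{\ell^p}\le Cs^{1-n/p}\|\omega\|_{L^p}$ for $2\le p\le\infty$. If $n\ge3$, real interpolation gives $\|a\|_{\ell^{n,\infty}}\le C\|\omega\|$. So in all cases $\|a\|_{\ell^{2n}}\le C\|\omega\|$.

The sequence $\nu(B(y,s))$ has $\ell^1$ norm at most $C\mathfrak m$ and $\ell^\infty$ norm at most $\theta\mathfrak m$. Now Hölder's inequality gives (8).

*Step 2: surgery.* Fix $\phi$ and put $\Lambda=\|d\phi\|+R^{-1}\|\phi\|_{L^n}$. We claim that for each cycle $T\ne0$ there is a cycle $T'$ of strictly smaller mass with
$$|(T-T')(\phi)|\le C_*\Lambda\,\big(\mathbf M(T)-\mathbf M(T')\big). \tag{9}$$

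Let $r_1$ be dyadic and comparable to $R$, with $2r_1$ small. If $R=\infty$, put $r_1=\infty$. Choose a dyadic $\varepsilon\le r_1$ with $\varepsilon\|d\phi\|_\infty\le\|d\phi\|$. Let $\mu=|T|$, and let $\alpha\in(0,1)$ be a constant to be fixed below.

The supremum of $s^{-\alpha}\mu(B(y,s))$, over all $y$ and all dyadic $s\in[\varepsilon,r_1]$, is positive and finite. Choose $B(x,r)$ attaining it up to a factor $2^\alpha$, and put $\mathfrak m=\mu(B(x,r))>0$. For all these $y$ and $s$,
$$\mu(B(y,s))\le(2s/r)^\alpha\,\mathfrak m. \tag{10}$$

Suppose first that $r<r_1$. Take a cutoff $0\le\chi\le1$ supported in $B(x,2r)$, equal to $1$ on $B(x,r)$, with $|d\chi|\le C/r$. Put $U=\chi T$. By (10) with $s=2r$,
$$\mathbf M(U)\le4\mathfrak m,\qquad \mathbf M(\partial U)\le Cr^{-1}(4^\alpha-1)\mathfrak m.$$
Using the cone operator of $B(x,2r)$, define the cycle
$$T'=T-\partial KU=(1-\chi)T+K\partial U.$$
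By (7), $\mathbf M(T')\le\mathbf M(T)-\mathfrak m+C(4^\alpha-1)\mathfrak m$, with $C$ independent of $\alpha$. Fix $\alpha$ so small that this is at most $\mathbf M(T)-\mathfrak m/2$. By (7), (8) and (10),
$$|(T-T')(\phi)|=|KU(d\phi)|\le C\mathfrak m\Big(\varepsilon\|d\phi\|_\infty+\|d\phi\|\sum_{\varepsilon\le s\le2r}(s/r)^{\alpha/(2n)}\Big)\le C\mathfrak m\|d\phi\|.$$
This proves (9) in this case.

If $r=r_1$, take $T'=0$. Apply (5) to $U=\chi T$, where $\chi$ is now a cutoff equal to $1$ on a sufficiently large ball. This gives $T(\phi)=P_rU(\phi)+S_rU(d\phi)$. By (4) and (8), the first term is at most $Cr_1^{-1}\|\phi\|_{L^n}\mathbf M(T)$. The second is estimated as above, with $\mathbf M(T)$ in place of $\mathfrak m$. So (9) holds again.

*Step 3: conclusion.* Fix $T$. The cycles $T'$ that satisfy (9) and $\mathbf M(T')\le\mathbf M(T)$ form a set containing $T$. This set is weak-* compact, since mass is lower semicontinuous. So it has an element of least mass. By Step 2 and the triangle inequality, that element is $0$. Hence $|T(\phi)|\le C_*\Lambda\mathbf M(T)$. ∎

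### Proof of Theorem 2

(a) We may take $r$ dyadic. Let $K$ be the cone operator of $B(x,2r)$. Each term of $K$ depends on $U$ only through its values on finitely many smooth forms. By (7), it follows that $KU(d\phi)=U(\beta)$ for a continuous form $\beta$ on $B(x,2r)$ satisfying $|\beta|\le C\sum_{s\le2r}s\,\mathcal A_sd\phi$. Thus
$$\|\beta\|_{L^n(B(x,2r))}\le Cr\|d\phi\|_{L^n(B(x,Cr))}.$$
By (6), $U(\beta)=U(\phi)$ for all cycles $U$ compactly supported in $B(x,2r)$. In particular $d\beta=d\phi$ weakly.

Take $\chi$ as in the first case of Step 2. By mollification, Theorem 1 applies to $\chi\beta$. Since $T(\phi)=T(\chi\beta)$, this gives (1).

If $\omega=d\phi\in L^n(M)$, then (1) bounds the functional $T\mapsto T(\phi)$ on compactly supported $L^1$ cycles. A Hahn–Banach extension to $L^1$ is the required bounded primitive.

(b) One direction is (a). Conversely, (1) shows that a smooth singular $k$-cycle in $B(x,r)$ annihilates all closed forms on $B(x,Cr)$. By de Rham's theorem it bounds there. In degrees $j\ge n$ the homology of a ball vanishes, because the ball is a connected noncompact $n$-manifold. ∎

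### Proof of Theorem 4

Here constants depend on $n,d_0,v_0$. Eigenforms lift to the orientation cover, so we may assume that $M$ is oriented. Bishop–Gromov comparison gives (V) with $R=1$.

In case (b), Grove and Petersen [GP] provide constants $A$ and $R$ such that $B(x,r)$ is contractible in $B(x,Ar)$ for all $r<R$. So $M$ has diffuse simplices of order $k=1$ in case (a), and of order $k=n-1$ in case (b).

Let $\phi$ be a smooth coexact $m$-form with $m\le k$. The current $U=\langle\phi,\cdot\rangle_{L^2}$ equals $\partial Z$ for a smooth current $Z$. Take a small dyadic $r$ comparable to $R$. The tuples in $X_r$ of diameter at most $4r$ span a complex of bounded size in degrees at most $n$. In this complex, $c_rU=\partial c_rZ$ is a boundary.

By (F), $c_rU=\partial z$ with $|z|\le C|c_rU|\le C\|\phi\|_2$. Then (5) and (4) give
$$\|\phi\|_2^2=U(\phi)=(D_rz+S_rU)(d\phi)\le C\|\phi\|_2\|d\phi\|_2.$$
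This is a uniform spectral gap on coexact $m$-forms.

For any small dyadic $r$, the equation $c_rU=0$ imposes at most $Cr^{-n}$ linear conditions on $\phi$. By (5) and (4), it implies $\|\phi\|_2\le Cr\|d\phi\|_2$. Together with the gap, the min–max principle now bounds the $j$-th coexact eigenvalue below by $cj^{2/n}$.

The positive spectrum on $p$-forms is the union of the coexact spectra in degrees $p$ and $p-1$. This proves (b), and (a) for $p=1$. By Hodge duality, the coexact spectra in degrees $m$ and $n-1-m$ agree. So $m=0,1$ cover all degrees when $n\le4$. ∎

## 4. Diffuse simplices from topology

Assume (Top). The singular fillings that it provides have no bound on their mass. We fill in the Poincaré dual complex instead, where (F) supplies bounds.

A *$q$-cochain at scale $s$* is a linear functional $a$ on $\mathcal C_q(s)$. It restricts to all smaller scales. Put $\delta a=a\circ\partial$ and $|a|=\sup_\sigma|a(\sigma)|$. We say that $a$ is *supported in* a ball $B$ if it vanishes on tuples with no vertex in $B$.

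If $a$ is defined at scale $8s$, with $s$ small and dyadic, define smooth forms $W_sa$ and $V_sa$ by
$$U(W_sa)=a(c_sU),\qquad U(V_sa)=a(h_sU).$$
Thus $W_sa=\sum a(y_0,\dots,y_q)\,\psi_{y_0}d\psi_{y_1}\wedge\dots\wedge d\psi_{y_q}$ is the usual Whitney form. By (3),
$$dW_s=W_s\delta,\qquad W_{2s}-W_s=dV_s+V_s\delta. \tag{11}$$
The coefficient bounds give
$$|W_sa|\le Cs^{-q}|a|,\qquad|V_sa|\le Cs^{1-q}|a|. \tag{12}$$
If $a$ is supported in $B$, both forms are supported within $4s$ of $B$. If $a$ is moreover an $n$-cocycle, then $I(a)=\int_MW_sa$ is independent of $s$, by (11).

**Lemma 7.** *Given $\varepsilon\in(0,1)$, there are $\varepsilon'\in(0,\varepsilon)$ and $C'$, depending only on $n,A,\varepsilon$, such that the following hold for all $x$ and all small $r$.*

*(i) There is an $n$-cocycle $a$ at scale $\varepsilon'r$, supported in $B(x,4Ar)$, with $I(a)=1$ and $|a|\le C'$.*

*(ii) Let $a$ be a $q$-cocycle at scale $\varepsilon r$ supported in $B(x,r)$, with $1\le q\le n$. If $q=n$, assume $I(a)=0$. Then $a=\delta b$ at scale $\varepsilon'r$, with $b$ supported in $B(x,4Ar)$ and $|b|\le C'|a|$.*

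*Proof.* Take a dyadic $s\in[\varepsilon'r,2\varepsilon'r)$. We choose $\varepsilon'$ so small that each distance $Cs$ below is less than $\varepsilon r/10$. Choose $\pi:M\to X_s$ moving points by at most $s$. It induces a chain map $\mathcal C(s)\to\mathcal C(3s)$.

Let $Q$ be the complex of tuples in $X_s$ of diameter at most $3s$, modulo those with no vertex in $B(x,3Ar)$. In degrees at most $n+1$, its size is bounded in terms of $n,A,\varepsilon$.

By (Top) and (2), there is a local chain map $\Phi$ from $\mathcal C(3s)$ to smooth singular chains, through degree $n+1$. We will use no bound on its mass.

(i) Take a finite smoothly triangulated region containing $B(x,5Ar)$, with mesh at most a dyadic number $s'\ll s$. After ordering its vertices, its chain complex is a subcomplex of $\mathcal C(s')$. Let $\iota$ be its inclusion into singular chains. Let $z$ be the sum of its positively oriented $n$-simplices. Then $\partial z$ lies outside $B(x,5Ar)$.

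Let $\nu$ be an $n$-form of integral $1$ supported in $B(x,r)$. Then $\sigma\mapsto\int_{\Phi\sigma}\nu$ is an $n$-cocycle of $Q$. By (2), $\Phi\pi z-\iota z=\partial Hz+H\partial z$, and $H\partial z$ misses $B(x,r)$. So this cocycle takes the value $1$ on $\pi z$.

By (F), the $n$-cocycles of $Q$ have a basis of bounded integer cocycles. One of them, $a_0$, is nonzero on $\pi z$. Since $\pi z$ is an integer chain, $|a_0(\pi z)|\ge1$. Put $a=(a_0\circ\pi)/a_0(\pi z)$. This is a bounded cocycle at scale $s$ with the required support, and $a(z)=1$.

By (2), $c_{s'}\iota$ is locally homotopic to the identity within $\mathcal C(Cs')\subset\mathcal C(s)$. Therefore $I(a)=a(c_{s'}\iota z)=a(z)=1$.

(ii) The closed form $W_sa$ has compact support in $B(x,2r)$. Poincaré duality $H^q_c(\Omega)\cong H_{n-q}(\Omega)$ is natural under inclusions of open sets. So (Top), or $I(a)=0$ when $q=n$, gives $W_sa=d\beta$ with $\beta$ compactly supported in $B(x,2Ar)$.

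Let $z$ represent a $q$-cycle of $Q$, so that all vertices of $\partial z$ lie outside $B(x,3Ar)$. By (2), $c_s\Phi z-z=\partial Hz+H\partial z$ in $\mathcal C(Cs)$. The cocycle $a$ vanishes on both terms on the right. Hence
$$a(z)=a(c_s\Phi z)=\int_{\Phi z}W_sa=\int_{\Phi\partial z}\beta=0.$$
So $a$ restricts to a coboundary on $Q$. By (F), it equals $\delta b_0$ there, with $|b_0|\le C'|a|$.

The prism operator
$$\Pi(x_0,\dots,x_m)=\sum_i(-1)^i(\pi x_0,\dots,\pi x_i,x_i,\dots,x_m)$$
satisfies $\mathrm{id}-\pi=\partial\Pi+\Pi\partial$. Thus $b=b_0\circ\pi+a\circ\Pi$ has the required properties at scale $s$. ∎

**Proof of Proposition 5 under (Top).** Regard $(n-m)$-cochains as $m$-chains, with boundary $\delta$. In degree $m=0$ use only cocycles, with total weight $I$. Run the inductions (2), using Lemma 7(i) for vertices and Lemma 7(ii) for fillings. There are at most $2n+1$ stages, and each changes the scale, the support radius and the norm by constant factors.

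We obtain a constant $\varepsilon>0$ and, for $\sigma\in\mathcal C_m(8r)$, cochains $a_r\sigma$ of degree $n-m$ (for $m\le n$) and $b_r\sigma$ of degree $n-m-1$ (for $m\le n-1$). They are bounded by $C$ and supported within $Cr$ of $\sigma$. At scale $\varepsilon r$ they satisfy
$$\delta a_r=a_r\partial,\qquad a_{2r}-a_r=\delta b_r+b_r\partial,\qquad I(a_r(x))=1.$$

Identify an $(n-m)$-form $\beta$ with the $m$-current $\omega\mapsto(-1)^{m(m+1)/2}\int\omega\wedge\beta$. Then $d$ corresponds to $\partial$. Fix a dyadic constant $\theta\le\varepsilon/16$, and set
$$D_r=W_{\theta r}a_r,\qquad E_r=W_{\theta r}b_r+V_{\theta r}a_{2r}.$$
By (11), $D_r$ is a local chain map and $D_{2r}-D_r=\partial E_r+E_r\partial$. By (12), $|D_r\sigma|\le Cr^{m-n}$ and $|E_r\sigma|\le Cr^{m+1-n}$ pointwise. The $L^2$ bounds follow from (V). ∎

## 5. Diffuse simplices from a lower Ricci bound

Assume (Ric). We use the following standard facts on small balls.

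- The scale-invariant $L^2$ Neumann Poincaré inequality for functions [Bu].
- The Sobolev inequality $\|u\|_{p}\le Cr^{1+n/p-n/2}\|du\|_2$ on $H^1_0(B(x,r))$, for some $p=p(n)>2$ [SC]. The lower-order term in [SC] is removed by the Neumann inequality on a comparable ball of at least twice the volume.
- The Cheng–Yau gradient estimate for harmonic functions [CY].
- The existence of smooth cutoffs $0\le\chi\le1$, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $|\Delta\chi|\le Cr^{-2}$ [ChC, Theorem 6.33].

Fix a smooth $1$-form $\phi$ on $M$, and put
$$\mathcal E(x,r)=\min\big\{\|\phi-du\|_{L^2(B(x,r))}:u\in H^1_{\rm loc}(B(x,r))\big\}.$$
The minimum is attained because the exact $L^2$ one-forms on a connected open set form a closed subspace. Minimizers are smooth, and $\mathcal E$ is nondecreasing in $r$.

**Proposition 8.** *For small $r$, $\ \mathcal E(x,r)\le Cr\|d\phi\|_{L^2(B(x,Cr))}$.*

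The proof plays two estimates against each other. Passing to larger balls increases $\mathcal E$ at most polynomially (Lemma 9). At most scales, passing to a smaller ball decreases it exponentially, up to a term involving $d\phi$ (Lemma 11).

### Polynomial growth

**Lemma 9.** *There is a constant $C_0\ge1$ such that, for small $r$,*
$$\mathcal E(x,2r)\le C_0\sup_{y\in B(x,C_0r)}\mathcal E(y,r).$$

*Proof.* We first recall Anderson's argument [An] that $H_1(B(x,r))\to H_1(B(x,8Nr))$ vanishes for a large constant $N$. The first group is generated by loops at $x$ of length less than $3r$. Suppose that such a loop $\gamma$ has infinite order in $\pi_1(B(x,8Nr))$.

Lift the minimal geodesics from $x$ to the universal cover of $B(x,8Nr)$. This gives a subset of $B(\tilde x,Nr)$ that projects injectively onto almost all of $B(x,Nr)$. Its translates by $\gamma,\dots,\gamma^N$ are disjoint and lie in the relatively compact ball $B(\tilde x,4Nr)$. Bishop's inequality gives $NA^{-1}(Nr)^n\le C(n)(4Nr)^n$, which is false for large $N$. Fix such an $N$.

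Let $\Omega=B(x,16Nr)$. Take a dyadic $s\in(r/200,r/100]$, and let $Y=X_s\cap B(x,17Nr)$. For $y\in Y$, let $u_y$ realize $\mathcal E(y,r)$, and put $e_0=\max_Y\mathcal E(y,r)$.

For $y,z\in Y$ at distance at most $4s$, let $a(y,z)$ be the mean of $u_z-u_y$ on $B(y,10s)$. The Poincaré inequality gives
$$\|u_z-u_y-a(y,z)\|_{L^2(B(y,10s))}\le Cre_0.$$
Adding three such estimates gives $|\delta a|\le Cr^{1-n/2}e_0$ on triples of diameter at most $4s$. By (F), there is a cocycle $a'$ on these tuples with $|a-a'|\le Cr^{1-n/2}e_0$.

The form $\xi=\sum a'(y,z)\psi_y\,d\psi_z$ is closed on $\Omega$. By the first part of the proof, it is exact on $B(x,2r)$. With $u=\sum_Y\psi_yu_y$, we have on $\Omega$
$$\phi-du+\xi=\sum_y\psi_y(\phi-du_y)-\sum_{y,z}\big(u_z-u_y-a'(y,z)\big)\psi_y\,d\psi_z.$$
The right side has $L^2$ norm at most $Ce_0$. ∎

### Almost conical scales

Fix $x$, and write $B_t=B(x,t)$ and $v(t)=\operatorname{vol}B_t$. Let $v_R(t)$ be the volume of a $t$-ball in the simply connected space of curvature $-R^{-2}$. By Bishop–Gromov comparison and (V), $\log(v/v_R)$ is nonincreasing on $(0,R)$, with total variation at most $C$.

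Call a small radius $t$ *$\eta$-good at $x$* if $t\le\eta R$ and $\log(v/v_R)$ drops by at most $\eta$ on $[4t,5t]$. In any geometric progression of small radii with ratio at least $2$, all but $N_0(n,A,\eta)$ terms are $\eta$-good at $x$.

Rescale so that a given $\eta$-good radius is $1$, and put $\rho=\frac12d(x,\cdot)^2$. Below, $o(1)$ denotes a quantity tending to $0$ with $\eta$, at a rate depending only on $n$ and $A$.

**Lemma 10.** *There is a smooth function $b$ on $B_4$ with $|\nabla b|\le C$ and $|b-\rho|\le o(1)$ on $B_1$, such that $J=\nabla^2b-g$ satisfies*
$$\Big|\int J(\gamma,\gamma)\Big|\le o(1)\int\big(|\gamma|^2+|\nabla\gamma|^2\big) \tag{13}$$
*for all Lipschitz $1$-forms $\gamma$ compactly supported in $B_1$.*

*Proof.* The construction of $b$ is due to Cheeger and Colding [ChC]; we include the argument. Laplacian comparison gives $\Delta\rho\le n+C\eta$ on $B_6$, as measures. For $\zeta=\min\{(\frac{25}2-\rho)_+,\frac92\}$, integration by parts gives
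$$\int\zeta\,(n-\Delta\rho)=(n+2)\int_4^5s\,v(s)\,ds-25v(5)+16v(4).$$
The right side vanishes when $v(s)$ is a multiple of $s^n$. It is therefore $O(\eta)$ at a good radius. Hence the measure $n-\Delta\rho$ has total variation $O(\eta)$ on $B_4$.

Solve $\Delta b=n$ with $b-8\in H_0^1(B_4)$. Then also $b-\rho\in H^1_0(B_4)$. Moser iteration gives $|b|\le C$. The Cheng–Yau estimate, applied to the harmonic function $b-nt^2/2$ on $B_4\times\mathbb R$, gives $|\nabla b|\le C$ on $B_3$.

Testing $\Delta(b-\rho)=n-\Delta\rho$ against the bounded function $b-\rho$ gives $\int_{B_4}|\nabla(b-\rho)|^2\le C\eta$. So $b-\rho$ is $o(1)$ in $L^2(B_4)$. By the gradient bound and (V), it is $o(1)$ uniformly on $B_1$.

Since $|\nabla\rho|^2=2\rho$, the function $|\nabla b|^2-2b$ is $o(1)$ in $L^1(B_2)$. Bochner's formula reads
$$\tfrac12\Delta(|\nabla b|^2-2b)=|J|^2+\operatorname{Ric}(\nabla b,\nabla b).$$
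Integrating against a cutoff with bounded Laplacian gives $\int_{B_1}|J|^2\le o(1)$.

To prove (13), normalize $\int(|\gamma|^2+|\nabla\gamma|^2)=1$. For $L>1$, put $\theta=\min\{1,(|\gamma|/L-1)_+\}$. Then
$$\Big|\int(1-\theta)J(\gamma,\gamma)\Big|\le4L^2\int_{B_1}|J|\le L^2o(1).$$
In the remaining term, integrate $\nabla^2b$ by parts once. Since $|\nabla b|\le C$ and $|\nabla(\theta\,\gamma\otimes\gamma)|\le C|\gamma||\nabla\gamma|\mathbf 1_{|\gamma|>L}$, we get
$$\Big|\int\theta J(\gamma,\gamma)\Big|\le C\big\|\gamma\mathbf 1_{|\gamma|>L}\big\|_2\le CL^{1-p/2}.$$
The last step uses the Sobolev inequality for $|\gamma|$. Choosing first $L$ large and then $\eta$ small proves (13). ∎

### Exponential decay

**Lemma 11.** *There is an absolute constant $C_1$ with the following property. For each $\lambda\ge4$ there is $\eta=\eta(n,A,\lambda)>0$ such that, whenever $t$ is $\eta$-good at $x$,*
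$$\mathcal E(x,t/\lambda)\le C_1\big(t\|d\phi\|_{L^2(B(x,t))}+e^{-\lambda}\mathcal E(x,t)\big).$$

*Proof.* We use an Agmon-type estimate for a Witten Laplacian. Rescale so that $t=1$. Put $\tau=64\lambda^2$ and $f=\tau b$, and let $\|\cdot\|_f$ be the norm of $L^2(B_1,e^{-f}d\mathrm{vol})$. For small $\eta$ we have $|f-\tau\rho|\le1$ on $B_1$. So $f\ge-1$ on $B_1$, and $f\le33$ on $B_{1/\lambda}$.

Let $d_f^*$ be the adjoint of $d$ for this weight. For compactly supported Lipschitz $1$-forms $\beta$, the weighted Bochner formula is
$$\|d\beta\|_f^2+\|d_f^*\beta\|_f^2=\|\nabla\beta\|_f^2+\int(\operatorname{Ric}+\tau g+\tau J)(\beta,\beta)\,e^{-f}.$$
Apply (13) to $\gamma=e^{-f/2}\beta$. The term containing $J$ is at most $C\tau^3o(1)(\|\beta\|_f^2+\|\nabla\beta\|_f^2)$ in absolute value. So for $\eta$ small in terms of $\lambda$,
$$\|d\beta\|_f^2+\|d_f^*\beta\|_f^2\ge32\lambda^2\|\beta\|_f^2. \tag{14}$$

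Let $\alpha=\phi-du$ minimize $\|\cdot\|_f$ over $u\in H^1_{\rm loc}(B_1)$. Then $\alpha$ is smooth, and
$$d\alpha=d\phi,\qquad d_f^*\alpha=0,\qquad\|\alpha\|_f^2\le e\,\mathcal E(x,1)^2.$$
The function $\zeta=(e^{-2\lambda d(x,\cdot)}-e^{-\lambda})_+$ is supported in $\overline{B_{1/2}}$ and satisfies $|d\zeta|\le2\lambda(\zeta+e^{-\lambda})$. For $\beta=\zeta\alpha$,
$$|d\beta|^2+|d_f^*\beta|^2\le2|d\phi|^2+2|d\zeta|^2|\alpha|^2\le2|d\phi|^2+16\lambda^2(\zeta^2+e^{-2\lambda})|\alpha|^2.$$
So (14) gives
$$\|\zeta\alpha\|_f^2\le\|d\phi\|_f^2+e^{-2\lambda}\|\alpha\|_f^2.$$
On $B_{1/\lambda}$ we have $\zeta\ge e^{-2}-e^{-4}$. The bounds on $f$ now give the lemma. ∎

### Conclusion

**Proof of Proposition 8.** Choose $\lambda=2^\ell\ge4$ so large that
$$C_1e^{-\lambda}\le\kappa:=\tfrac12C_0^{-\ell}.$$
This fixes $\eta$, and hence $N_0$. Let $N>N_0$ be a constant to be chosen, and put $t_i=\lambda^ir$ for $0\le i\le N$.

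Apply Lemma 11 at the good radii among $t_1,\dots,t_N$, and monotonicity of $\mathcal E$ at the others. This gives
$$\mathcal E(x,r)\le2C_1t_N\|d\phi\|_{L^2(B(x,t_N))}+\kappa^{N-N_0}\mathcal E(x,t_N).$$
Applying Lemma 9 a total of $\ell N+1$ times gives
$$\mathcal E(x,t_N)\le C_0^{\ell N+1}\sup_{y\in B(x,C_0t_N)}\mathcal E(y,r/2).$$
The product of the two coefficients is $\kappa^{N-N_0}C_0^{\ell N+1}=2^{-N}\kappa^{-N_0}C_0$. Fix $N$ so that this is at most $1/2$. Then for all $x$ and all small $r$,
$$\mathcal E(x,r)\le Cr\|d\phi\|_{L^2(B(x,Cr))}+\tfrac12\sup_{y\in B(x,Cr)}\mathcal E(y,r/2).$$
Iterate this inequality. All balls that occur lie in $B(x,2Cr)$. The remainder after $j$ steps is at most $2^{-j}\|\phi\|_{L^2(B(x,2Cr))}$, which tends to $0$. Summing the other terms proves the proposition. ∎

**Proof of Proposition 5 under (Ric).** Let $Z$ be a cycle of dimension $0$ or $1$, with an $L^2$ density compactly supported in a small ball $B(x,r)$. The Neumann inequality in dimension $0$, and Proposition 8 in dimension $1$, give
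$$|Z(\phi)|\le Cr\|Z\|_2\|d\phi\|_{L^2(B(x,Cr))}$$
for all test forms $\phi$ on $M$. By Hahn–Banach, $Z=\partial S$ with $S$ supported in $\overline{B(x,Cr)}$ and $\|S\|_2\le Cr\|Z\|_2$.

For a vertex $x$, let $D_r(x)$ be the normalized volume measure of $B(x,r)$. With these fillings, the inductions (2) produce $D_r$ through degree $2$ and $E_r$ through degree $1$, with the required bounds. ∎

This completes the proofs of Theorems 1, 2 and 4.

## 6. Proof of Theorem 3

Use coordinates $(y,s)$ on $\mathbb R^n$, with $y=(x,t)\in\mathbb R^{n-2}\times\mathbb R$. Write $\langle x\rangle=(e^2+|x|^2)^{1/2}$. Fix $\beta\in C_c^\infty(\mathbb R)$ with $0\le\beta\le1$ and $\beta=1$ on $[-2,2]$. Define
$$g=|dy|^2+w^2ds^2,\qquad w=1+\beta(s)\Big(\langle t\rangle+\langle x\rangle\big(\log\langle x\rangle\big)^{3/2}\Big).$$

**Geometry.** Since $w\ge1$, the metric is complete, and $B(0,r)$ lies in the Euclidean ball of radius $r$. The volume form is $w\,dy\,ds$, which gives the stated volume bound.

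In the orthonormal coframe $dy^i$, $w\,ds$, the only nonzero connection forms are $\pm(\partial_iw)\,ds$. So the only nonzero curvature forms are $\pm\sum_j(\partial_i\partial_jw)\,dy^j\wedge ds$. Every tangent plane has an orthonormal basis $X,Y$ with $ds(X)=0$, and its sectional curvature is
$$-\big(w\,ds(Y)\big)^2\,\frac{\partial_y^2w(X,X)}{w}.$$
The function $w$ is convex in $y$, with bounded Hessian in $y$. Hence $-C\le\sec\le0$. We also have $|ds|=1/w$ and $|\nabla dt|=|\partial_tw|/w\le1/w$.

**Test forms.** Choose $u\in C_c^\infty((-1,1))$ with $u(0)=1$, and $\chi\in C_c^\infty((1,4))$ with $\chi=1$ on $[2,3]$. For large $L$, put
$$\phi_L=u(s)\,\chi\big(L^{-1}\log|y|\big)\,dt.$$
Then
$$|\nabla\phi_L|\le C\Big(\frac1w+\frac1{L|y|}\Big).$$
The support of $\phi_L$ is covered by $O(L)$ shells $\{\varrho\le|y|\le2\varrho,\ |s|\le1\}$ with $e^L\le\varrho\le e^{4L}$. On each shell,
$$c\big(\varrho+L^{3/2}|x|\big)\le w\le CL^{3/2}\varrho.$$
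For the lower bound, note that $w\ge\varrho$, and consider separately $|x|\ge\varrho^{1/2}$ and $|x|<\varrho^{1/2}$.

Each shell therefore contributes to $\int|\nabla\phi_L|^n\,w\,dy\,ds$ at most
$$C\varrho\int_{\mathbb R^{n-2}}\big(\varrho+L^{3/2}|x|\big)^{1-n}dx+CL^{3/2-n}\le C\big(L^{-3(n-2)/2}+L^{3/2-n}\big).$$
For $n\ge3$ this is at most $CL^{-3/2}$. Summing over the shells,
$$\|\nabla\phi_L\|_{L^n}^n\le CL^{-1/2}\longrightarrow0.$$

**Test cycles.** Put $\ell=e^{2L}$, and let $\Gamma_L$ be the boundary of the rectangle $\{x=0,\ \ell\le t\le2\ell,\ 0\le s\le1\}$. Its length is at most $C\ell$. Only the side $s=0$ contributes to the circulation, so $|\int_{\Gamma_L}\phi_L|=\ell$.

Mollify the current $\ell^{-1}\Gamma_L$ in these coordinates at a sufficiently small scale. This gives a smooth compactly supported $1$-cycle, that is, a vector field $f_L$ with $\operatorname{div}_gf_L=0$. It satisfies
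$$\|f_L\|_{L^1}\le C,\qquad\Big|\int\phi_L(f_L)\,d\mathrm{vol}\Big|\ge\tfrac12.$$
Since $\|\nabla\phi_L\|_{L^n}\to0$, (BB) fails. ∎
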